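\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mQ}{\widehat{\mathcal{Q}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Unif}{\mathrm{Unif}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\title{Exact nonparametric selective inference with a root-$n$ holdout}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Data splitting is valid after any selection algorithm and under any distribution, but it discards the data used for selection. Conditional selective inference reuses those data, but it has relied on a parametric model or on a Gaussian approximation to the statistics that drive the selection. We show that both advantages can be had at once. Swapping observations with a small holdout produces a path of data sets on which the position of the observed data follows a one-parameter exponential family, whatever the distribution and the algorithm. This gives $p$-values for quantiles, bounded means and other moment conditions that are exactly uniform given selection, in finite samples, in any dimension, and for events of any positive probability. For least squares coefficients in a selected model, the coverage error vanishes uniformly over algorithms and events. Once the holdout is much larger than $\sqrt n$, the test is asymptotically equivalent to the optimal Gaussian selective test in the classical setting. We prove that no valid method achieves this for all algorithms with a holdout of order $\sqrt n$. As a by-product, we obtain a selective central limit theorem for the pivot of Tian and Taylor in dimensions with $\log p=o(\sqrt n)$.

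\medskip\noindent
\emph{AMS subject classifications:} Primary 62G10; secondary 62G20, 62J05.\\
\emph{Keywords:} selective inference, nonparametric, data carving, exact tests, differential privacy.
\end{abstract}

\section{Introduction}

A hypothesis suggested by the data cannot be tested as though it had been fixed in advance. \emph{Selective inference} asks for error guarantees conditional on the event that the hypothesis was chosen \citep{lee,fst}; see \citet{review} for a recent review. There are two standard routes to such a guarantee. Data splitting \citep{cox} allows any selection algorithm and any sampling distribution, but tests on the held-out data alone. Conditioning on the selection event uses all the information that selection has left over, but one has to know the law of the data well enough to condition.

\citet{tt18} brought the second route to nonparametric problems. They showed that when selection depends on a fixed number of asymptotically Gaussian statistics, and suitable noise is added to these, the Gaussian selective pivot is asymptotically uniform. They left the high-dimensional case open. Behind it lies a broader question: can one have the efficiency of conditioning together with the generality of splitting?

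In this work we answer that question for independent sampling. The price is a holdout slightly larger than the square root of the sample size, and in general this price cannot be reduced. The idea is easiest to see for a proportion.

\subsection{A first example}\label{sec:first}

\begin{example}[File drawer with a black box]\label{ex:one}
Each of $n$ independent subjects has a binary outcome with success probability $\theta$, and any number of other measurements. A program inspects the whole data set $D$ and reports the study with probability $W(D)$. We want a $p$-value for $\theta$ that is valid among reported studies.
\end{example}

If the program looked only at the number of successes, we would multiply the binomial law by $W$ and renormalize. In general we need the probability of a report given the number of successes. This depends on the joint law of all the other measurements, which is unknown.

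\begin{example}[File drawer with a small holdout]\label{ex:two}
Suppose a few further subjects were withheld from the program. Starting from $D$, replace randomly chosen failures by withheld successes, one at a time. Starting again from $D$, replace randomly chosen successes by withheld failures. This gives a sequence of data sets $D^{(k)}$, where $D^{(k)}$ has $k$ successes. Divide the steps between the two directions at random, so that $D$ has a uniformly distributed position in the sequence.
\end{example}

We will show that, given the sequence and given that the study was reported, the probability that $D^{(k)}$ is the observed data set is exactly proportional to
\begin{equation}\label{eq:binomial}
\binom nk\theta^k(1-\theta)^{n-k}\,W(D^{(k)}).
\end{equation}
The unknown law of the other measurements has disappeared. Moreover, the binomial weights are concentrated on about $\sqrt n$ values of $k$, so the sequence need not be much longer than that.

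\subsection{Nonparametric targets}

Our main result extends \eqref{eq:binomial} to every parameter defined by a bounded moment condition $\E\psi(X)=0$, although such a problem has no low-dimensional sufficient statistic.

Earlier results that reuse the selection data for such parameters are asymptotic. \citet{mt16}, \citet{panigrahi} and \citet{bakshi} extend the theory of \citet{tt18} to rare selection events, for selection based on asymptotically linear statistics. Methods that treat the algorithm as a black box either assume that it acts through approximately Gaussian statistics \citep{mtt19,liu22} or simulate from a specified model \citep{liu25,he26}; see also \citet{agents}. Stability and differential privacy give finite-sample guarantees that are averaged over the outcome of selection \citep{dwork,zj}. Exact conditional randomization tests are available for sharp null hypotheses in designed experiments \citep{freidling}. Without selection, \citet{rw} give finite-sample valid and asymptotically efficient intervals for a bounded mean.

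Two ingredients of our construction are borrowed. Hiding the data at a uniform position in a Markov chain is the serial method of \citet{bc}. A weighted form of it appears in \citet{neal}, and \citet{chengao} apply the construction of \citet{bc} to selective inference for clustering. Size-biasing the positive and negative parts of a centered variable is familiar from Skorokhod embedding; see \citet{pinelis}. What is new, to our knowledge, is a chain that can be run without knowing the distribution, has an exact one-parameter likelihood, and moves in the efficient direction.

\subsection{Regression coefficients}

For a least squares coefficient in a selected model, the tests of \citet{lee} and \citet{fst} are exact under Gaussian errors. \citet{tt17} and \citet{trtw} justify the first of these asymptotically, on average over the selected model, and \citet{trtw} show that it can fail in high dimensions. \citet{ry} and \citet{perry} obtain conditional guarantees after adding Gaussian noise, with restrictions on the shape and the probability of the selection event. For arbitrary algorithms and misspecified models, the available method is data splitting \citep{rwg}.

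We give intervals whose conditional coverage error tends to zero at a rate that does not involve the algorithm, the number of candidate variables, or the probability of the event. For a selected model with $s$ variables, the holdout must be much larger than $\sqrt n\,(s+\log^2n)$.

\subsection{Outline of the paper}

Let $n$ be the number of observations used for selection and $m$ the size of the holdout. We establish three properties.
\begin{itemize}
\item \emph{Validity.} The $p$-value is exactly uniform given selection, for all $n$ and $m$ (Theorem~\ref{thm:exact}).
\item \emph{Power.} It detects effects of order $n^{-1/2}+m^{-1}$, where data splitting needs $m^{-1/2}$, after any selection event of non-vanishing probability (Theorem~\ref{thm:power}). For $\sqrt n\ll m\ll n$ it is asymptotically optimal in the classical setting (Theorem~\ref{thm:efficient}).
\item \emph{Sharpness.} Neither the term $m^{-1}$ nor the requirement $m\gg\sqrt n$ can be improved by any method (Theorem~\ref{thm:lower}).
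\end{itemize}
Section~\ref{sec:path} constructs the path, and Section~\ref{sec:power} bounds the power. Section~\ref{sec:regression} treats regression. Section~\ref{sec:gauss} identifies the Gaussian limit and derives the high-dimensional selective central limit theorem. Section~\ref{sec:lower} gives the lower bound. The longer proofs are in Section~\ref{sec:proof} and the appendix.

\section{Selective likelihood along a path}\label{sec:path}

The data $D=(X_1,\dots,X_n)$ and a holdout of $m$ further points are drawn independently from an unknown law $F$ on a measurable space $\cX$. A selection algorithm $\mQ(D,\omega)$ returns a set of questions. It may use an independent randomization $\omega\sim\mathbb Q$, and it does not see the holdout. Fix a question $M$ and put
\[
W(D)=\mathbb Q\{\omega:M\in\mQ(D,\omega)\},\qquad \pi=\E W(D).
\]
We assume only that $W$ is measurable and that $\pi>0$. In particular, $\mQ$ may include cross-validation or many rounds of adaptive queries. We write $\Pp$ for probability before selection and $\Pp^*$ for probability given $\{M\in\mQ(D,\omega)\}$. For events that do not involve $\omega$, the two are related by the selective likelihood ratio of \citet{tt18},
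\begin{equation}\label{eq:lr}
d\Pp^*/d\Pp=W(D)/\pi .
\end{equation}

The question $M$ specifies a function $\psi:\cX\to[-B,B]$, with $B$ known, and asks whether $\E\psi(X)=0$. Some restriction such as boundedness is needed even without selection \citep{bs}. Let $\psi_\pm$ be the positive and negative parts of $\psi$, and let $a_\pm=\E\psi_\pm$. When $a_+$ and $a_-$ are both positive, define
\[
\lambda=\log(a_+/a_-),\qquad F_\pm(dx)=\psi_\pm(x)F(dx)/a_\pm .
\]
Thus $\lambda$ has the sign of $\E\psi$. For a function $f$ on $\cX$ and a data set $x\in\cX^n$, we write $f[x]=\sum_if(x_i)$. The letter $C$ denotes a constant, universal unless stated otherwise.

\subsection{The swap path}

\begin{definition}[Swap path]\label{def:path}
Fix a cap $\bar L\in\{1,2,\dots,\infty\}$.
\begin{enumerate}
\item Keep each holdout point $x$ independently with probability $|\psi(x)|/B$. The kept points with $\psi>0$ form the \emph{positive reserve}, and those with $\psi<0$ form the \emph{negative reserve}. Let $N_+$ and $N_-$ be their sizes, and put $L=\min(N_+,N_-,\bar L)$.
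\item Draw $J$ uniformly from $\{0,\dots,L\}$ and set $D_J=D$.
\item For $k=J,\dots,L-1$, obtain $D_{k+1}$ from $D_k$ by an \emph{up move}: choose an entry with probability proportional to $\psi_-$, and replace it by the next unused point of the positive reserve.
\item For $k=J,\dots,1$, obtain $D_{k-1}$ from $D_k$ by a \emph{down move}: choose an entry with probability proportional to $\psi_+$, and replace it by the next unused point of the negative reserve.
\end{enumerate}
If a move finds no entry of positive weight, the remaining positions on that side stay empty. The \emph{path} is the sequence $(D_0,\dots,D_L)$, without the label $J$.
\end{definition}

On the occupied positions define weights, up to a common factor, by
\begin{equation}\label{eq:weights}
\frac{r_{k+1}}{r_k}=\frac{\psi_-[D_k]}{\psi_+[D_{k+1}]},\qquad q_k(u)=e^{uk}\,r_k\,W(D_k),\quad u\in\R .
\end{equation}
All other $k\in\Z$ get weight zero. With an independent $U\sim\Unif(0,1)$, the \emph{path pivot} is
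\begin{equation}\label{eq:pivot}
P(u)=\frac{\sum_{k>J}q_k(u)+Uq_J(u)}{\sum_kq_k(u)} .
\end{equation}

\begin{theorem}[Exact selective pivot]\label{thm:exact}
Let $n$, $m$, $F$ and the selection algorithm be arbitrary, with $\pi>0$.
\begin{enumerate}
\item[(a)] If $a_+,a_->0$, then $\Pp^*(J=k\mid D_0,\dots,D_L,N_+,N_-)\propto q_k(\lambda)$, and $P(\lambda)\sim\Unif(0,1)$ under $\Pp^*$.
\item[(b)] The function $P(u)$ is nondecreasing, and $|P(u)-P(u')|\le L|u-u'|/4$.
\item[(c)] For every $\alpha\in(0,1)$, the probability $\Pp^*(P(0)\le\alpha)$ equals $\alpha$ if $\E\psi=0$. It is at most $\alpha$ if $\E\psi\le0$, and at least $\alpha$ if $\E\psi\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Condition on $(N_+,N_-)$. The reserves are then independent samples from $F_+$ and $F_-$, independent of $D$. So the up and down moves are Markov kernels $\mathsf K_+$ and $\mathsf K_-$ on $\cX^n$, enlarged by an absorbing empty state. As measures on $\cX^n\times\cX^n$,
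\begin{equation}\label{eq:balance}
a_+\,\psi_-[x]\,F^n(dx)\,\mathsf K_+(x,dy)=a_-\,\psi_+[y]\,F^n(dy)\,\mathsf K_-(y,dx).
\end{equation}
Indeed, both sides equal
\[
\sum_{i=1}^n\psi_-(x_i)F(dx_i)\;\psi_+(y_i)F(dy_i)\;F^{n-1}(dx_{-i})\,\delta_{x_{-i}}(dy_{-i}).
\]
Before selection, the law of the path $(x^0,\dots,x^L)$ given $J=j$ is
\[
\Pi_j=F^n(dx^j)\prod_{k=j}^{L-1}\mathsf K_+(x^k,dx^{k+1})\prod_{k=1}^{j}\mathsf K_-(x^k,dx^{k-1}).
\]
The laws $\Pi_j$ and $\Pi_{j+1}$ differ only in the factors that generate the pair $(x^j,x^{j+1})$. By \eqref{eq:balance}, on the set where both of these positions are occupied,
\[
a_+\,\psi_-[x^j]\,\Pi_j=a_-\,\psi_+[x^{j+1}]\,\Pi_{j+1}.
\]
Under each $\Pi_j$, the occupied positions form an interval containing $j$, and $\psi_-[x^k]\,\psi_+[x^{k+1}]>0$ whenever $k$ and $k+1$ are both occupied. Restrict to such paths with a given occupied interval $[k_0,k_1]$. There $\Pi_k=e^{\lambda(k-k_0)}(r_k/r_{k_0})\Pi_{k_0}$ for $k\in[k_0,k_1]$, and $\Pi_k=0$ for the other $k$. Since $J$ is uniform, Bayes' rule gives
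\begin{equation}\label{eq:nu}
\nu_k:=\Pp(J=k\mid D_0,\dots,D_L,N_+,N_-)\propto e^{\lambda k}r_k .
\end{equation}
By \eqref{eq:lr}, selection multiplies this by $W(D_k)$. Hence $P(\lambda)$ is the randomized survival function of $J$ under its conditional law, and it is uniform.

(b) The pivot $P(u)$ is the mean of $v(k)=\one\{k>J\}+U\one\{k=J\}$ under the law proportional to $q_k(u)$. Its derivative in $u$ is the covariance of $v(k)$ and $k$. These are nondecreasing functions with values in $[0,1]$ and $[0,L]$, so the covariance lies in $[0,L/4]$.

(c) If $a_+a_-=0$, then $L=0$ and $P(0)=U$. Otherwise combine (a) and (b).
\end{proof}

From now on we assume $a_+,a_->0$. The interval
\begin{equation}\label{eq:interval}
I=\{u:\alpha/2\le P(u)\le1-\alpha/2\}
\end{equation}
then covers $\lambda$ with selective probability exactly $1-\alpha$.

\begin{remark}[Black boxes]\label{rem:blackbox}
It is not necessary to know $W$. One may replace $W(D_k)$ by $\one\{M\in\mQ(D_k,\omega_k)\}$, where $\omega_J=\omega$ and the other seeds are drawn afresh. Before selection, and given $L$, the seeds are independent of $J$ and of the path. So Theorem~\ref{thm:exact} holds after conditioning on them as well. The test then costs $L$ further runs of the algorithm.
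\end{remark}

\subsection{The file drawer, medians and subgroups}

In Example~\ref{ex:two}, take $\psi=1$ for a success and $\psi=-1$ for a failure. Then $e^\lambda=\theta/(1-\theta)$, and at a data set with $k$ successes the ratio in \eqref{eq:weights} is $(n-k)/(k+1)$. This proves \eqref{eq:binomial}.

More generally, suppose the target $\theta$ solves $\E\psi_\theta(X)=0$. Inverting the tests based on $\psi_\theta$ gives a confidence set with exact selective coverage. The following targets are included.
\begin{itemize}
\item The mean of a bounded response $y$, with $\psi_\theta=y-\theta$. This covers the example in Lemma~1 of \citet{tt18}, where the Gaussian pivot fails even in the limit.
\item The median of the best of any number of groups, with $\psi_\theta=\operatorname{sign}(y_j-\theta)$ for the selected group $j$. Only continuity of the distribution function is needed, and no density is estimated.
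\item The mean of a bounded response in a selected region $R$, such as the leaf of a tree, with $\psi_\theta=\one\{x\in R\}(y-\theta)$.
\end{itemize}
The path has no power when one reserve is empty, as happens for $\theta$ outside the range of $y$. Such gross departures are detected by the sign test based on $(N_+,N_-)$. Under the null hypothesis that test is independent of $P(0)$, so the two can be combined exactly.

\section{Power after arbitrary selection}\label{sec:power}

The influence function of $\lambda$ is
\[
\phi=\phi_+-\phi_-,\qquad\phi_\pm=\psi_\pm/a_\pm,
\]
and $\E\phi_\pm=1$. Put $\sigma^2=\E\phi^2$ and
\begin{equation}\label{eq:Delta}
\Delta=\frac\sigma{\sqrt n}+\E\frac1{L+1}\le\frac\sigma{\sqrt n}+\frac Bm\Big(\frac1{a_+}+\frac1{a_-}\Big)+\frac1{\bar L}.
\end{equation}
The inequality holds because $N_\pm$ is binomial with mean $ma_\pm/B$.

We call the selection \emph{$\epsilon$-stable} if $W(x)\le e^\epsilon W(x')$ whenever $x$ and $x'$ differ in one entry. Every outcome of an $\epsilon$-differentially private algorithm has this property.

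\begin{theorem}\label{thm:power}
Let $\rho=\Delta/\pi$. If the selection is $\epsilon$-stable, we may instead take $\rho=\Delta+\epsilon$. Then for all $\delta\in(0,1]$ and $\alpha,\zeta\in(0,1)$,
\[
\Pp^*\big(P(\lambda-\delta)>\alpha\big)\le\zeta+\frac{C\rho}\delta\Big(1+\log\frac1{\alpha\zeta}\Big).
\]
The same bound holds for $\Pp^*(P(\lambda+\delta)<1-\alpha)$. In particular, if $\rho\to0$, the interval \eqref{eq:interval} has length $O_{\Pp^*}(\rho)$.
\end{theorem}

Suppose that $a_\pm/B$ are bounded below and $\bar L=\infty$. The length is then of order $n^{-1/2}+m^{-1}$ after any algorithm, provided $\pi$ is bounded below. The same holds for arbitrarily rare outcomes of an $O(n^{-1/2})$-stable algorithm. In this sense a holdout of size $m$ does the work of $\min(m^2,n)$ observations.

\begin{proof}
Let $\nu(W)=\sum_k\nu_kW(D_k)$ and $\nu^*_k=\nu_kW(D_k)/\nu(W)$, so that $\nu^*$ is the law in Theorem~\ref{thm:exact}(a). With $d=\lceil\delta^{-1}\log(1/(\alpha\zeta))\rceil$,
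\[
P(\lambda-\delta)\le\frac{\sum_{k\ge J}e^{-\delta(k-J)}\nu_k^*}{\sum_ke^{-\delta(k-J)}\nu_k^*}\le\frac{\alpha\zeta}{\nu^*\{k\le J-d\}} .
\]
Let $j_0$ be the largest integer with $\nu^*\{k\le j_0\}<\zeta$. Then $P(\lambda-\delta)>\alpha$ forces $J\le j_0+d$. Given the path, this has probability at most $\zeta+d\max_k\nu_k^*$. It remains to show that $\E^*\max_k\nu^*_k\le C\rho$.

First suppose the selection is $\epsilon$-stable. We may assume $\epsilon\le1$ and $\sigma\le\sqrt n$. Since $\max_k\nu^*_k\le\sum_k(\nu_k^*-\nu^*_{k+1})_+$,
\[
\E^*\max_k\nu_k^*\le\E^*(1-\nu^*_{J+1}/\nu^*_J)_+ .
\]
The event $J=L$ has probability $\E(L+1)^{-1}$. On its complement, let $Y\sim F_+$ be the first point of the positive reserve. Then
\[
\frac{\nu_{J+1}^*}{\nu_J^*}\ge e^{-\epsilon}\frac{\phi_-[D]}{\phi_+[D]+\phi(Y)},\qquad\E\phi(Y)=\E\phi_+^2\le\sigma^2 .
\]
For $x\ge0$ and $y>0$ we have $(1-e^{-\epsilon}x/y)_+\le\epsilon+2(|x-n|+|y-n|)/n$, as one sees by treating $y<n/2$ and $y\ge n/2$ separately. Under $\Pp^*$, the law of $X_i$ given $X_1,\dots,X_{i-1}$ has density in $[e^{-\epsilon},e^\epsilon]$ with respect to $F$. Splitting $\phi_\pm[D]$ into conditional means and martingale differences therefore gives
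\[
\E^*\big|\phi_\pm[D]-n\big|\le n(e^\epsilon-1)+\sigma\sqrt{ne^\epsilon}.
\]
Together these bounds give $\E^*\max_k\nu_k^*\le C(\Delta+\epsilon)$.

The case $W\equiv1$ shows that
\begin{equation}\label{eq:maxnu}
\E\max_k\nu_k\le C\Delta .
\end{equation}
For general $W$ we have $\nu_k^*\le\nu_k/\nu(W)$, and the law of the path under $\Pp^*$ has density $\nu(W)/\pi$ with respect to its law under $\Pp$. Hence $\E^*\max_k\nu_k^*\le C\Delta/\pi$.

The bound for $P(\lambda+\delta)$ follows by replacing $\psi$ with $-\psi$, which reverses the path.
\end{proof}

\section{Inference for regression coefficients}\label{sec:regression}

Let $X=(x,y)\in\R^p\times\R$, with $p$ arbitrary. The question $M$ now names a set $E$ of at most $s$ variables and a contrast $\eta$. We do not assume a linear model. The target is
\[
\theta=\eta^T\beta,\qquad\beta=\Sigma^{-1}\E[x_Ey],\qquad\Sigma=\E[x_Ex_E^T].
\]
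Its influence function is $\psi_0=\eta^T\Sigma^{-1}x_E\,e$, where $e=y-x_E^T\beta$. We assume that, for a fixed constant $C_0$,
\begin{equation}\label{eq:moments}
\begin{gathered}
e\text{ and }v^T\Sigma^{-1/2}x_E\text{ have sub-Gaussian norm at most }C_0\text{ for all unit vectors }v,\\
\eta^T\Sigma^{-1}\eta\le C_0,\qquad\E\psi_0^2\ge1/C_0 .
\end{gathered}
\end{equation}

The function $\psi_0$ involves nuisance parameters. As in one-step estimation and double machine learning \citep{dml}, it is enough to estimate them at rate $o(n^{-1/4})$. A holdout much larger than $\sqrt n$ does exactly this.

Take a holdout consisting of three blocks of $m$ points each.
\begin{enumerate}
\item From the first block compute the empirical versions $\hat\Sigma$, $\hat\beta$ and $\hat\theta=\eta^T\hat\beta$. Let $\psi$ be the function $\tilde\psi=\eta^T\hat\Sigma^{-1}x_E(y-x_E^T\hat\beta)$ clipped to $[-B,B]$, where $B=\log^2n$.
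\item Let $\hat a$ be the average of $|\psi|/2$ over the second block.
\item Build the path from the third block, with $\bar L=\lceil(m\sqrt n/s)^{1/2}\rceil$. Report the interval $\hat\theta+\hat aI$, with $I$ as in \eqref{eq:interval}.
\end{enumerate}
If $\hat\Sigma$ is singular or $\hat a=0$, report the whole line. A single path gives the entire interval.

\begin{theorem}\label{thm:regression}
Suppose that $m\le n$ and $m/\{\sqrt n(s+\log^2n)\}\to\infty$. Then
\[
\sup\big|\Pp^*(\theta\in\hat\theta+\hat aI)-(1-\alpha)\big|\to0 .
\]
The supremum is over all $p$, all $(F,E,\eta)$ satisfying $|E|\le s$ and \eqref{eq:moments}, and all selection algorithms and events with $\pi>0$. If $\pi$ is bounded away from zero, or if the selection is $O(n^{-1/2})$-stable, the interval has length $O_{\Pp^*}(n^{-1/2})$.
\end{theorem}

The proof is in Appendix~\ref{app:regression}. When $s=o(\sqrt n)$, the holdout can be a vanishing fraction of the sample. The coverage statement applies, for instance, to the cross-validated LASSO with $p\gg n$, with or without added noise.

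\section{Gaussian limit and efficiency}\label{sec:gauss}

We now compare the path pivot with the pivot of Gaussian theory. Suppose that selection depends on the data through a vector of means,
\[
W(D)=w(Z),\qquad Z=n^{-1/2}\xi[D],\qquad\xi:\cX\to\R^p .
\]
Let $T=n^{-1/2}\phi[D]$ and $\gamma=\E[\xi\phi]$, and define
\begin{equation}\label{eq:G}
G(\tau,z)=\frac{\int_0^\infty e^{-\tau t-\sigma^2t^2/2}\,w(z+t\gamma)\,dt}{\int_{-\infty}^\infty e^{-\tau t-\sigma^2t^2/2}\,w(z+t\gamma)\,dt},
\end{equation}
with $0/0=0$. If $(T,Z)$ were Gaussian, $G(T,Z)$ would be the survival function of $T$ given selection and given $Z-T\gamma/\sigma^2$. This is the pivot of \citet{tt18}. It reduces to that of \citet{lee} when $w$ is the indicator of a polyhedron. Its value does not change if $\phi$ is multiplied by a positive constant.

The link with the path is that an up move changes $\xi[D]$, on average, by approximately
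\[
\E[\xi\phi_+]-\E[\xi\phi_-]=\gamma .
\]
So the path follows the line in \eqref{eq:G} for every $\xi$ at once, without being told which statistics the algorithm uses.

\subsection{A selective central limit theorem in high dimensions}

In this subsection every object may depend on $n$. We assume that $\xi$ takes values in $[-1,1]^p$, and that for some $\kappa\ge1$,
\begin{equation}\label{eq:lip}
|\log w(z)-\log w(z')|\le\kappa\|z-z'\|_\infty\qquad\text{for all }z,z'\in\R^p .
\end{equation}
There is no condition on the mean of $\xi$ or on $\pi$.

\begin{theorem}\label{thm:gauss}
Assume \eqref{eq:lip} and $|\phi|\le b$. Suppose that $b^2\kappa^3\log(ep)=o(\sqrt n)$ and that $L/(\kappa\sqrt n)\to\infty$ in probability. Then for any sequence $h$ with $|h|\le\kappa$,
\[
P(\lambda+h/\sqrt n)-G(T-h,Z)\to0\qquad\text{in }\Pp^*\text{-probability}.
\]
\end{theorem}

Because $P(\lambda)$ is exactly uniform, the theorem also determines the limit law of the Gaussian pivot. For this purpose the holdout is only a device in the proof, and none has to be collected.

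\begin{corollary}[High-dimensional selective CLT]\label{cor:clt}
Fix $v_0>0$. Assume \eqref{eq:lip}, and let $\phi$ be a positive multiple of $\xi_j-\E\xi_j$ for a coordinate $j$ with variance at least $v_0$. If $\kappa^3\log(ep)=o(\sqrt n)$, then
\[
\sup_{0\le x\le1}\big|\Pp^*(G(T,Z)\le x)-x\big|\to0,
\]
uniformly in $F$, $\xi$, $w$ and $j$. The same holds when $\gamma$ and $\sigma^2$ are replaced by the corresponding sample covariances of $D$.
\end{corollary}

\begin{example}[The best $s$ of $p$ means]
Add independent logistic noise of fixed scale $\tau$ to the coordinates of $Z$, and select the $s$ largest. If $\|z-z'\|_\infty\le t$, then raising the noise of each winner by $2t$ turns a realization that selects the set $E$ at $z$ into one that selects $E$ at $z'$. This changes the noise density by a factor of at most $e^{2st/\tau}$. Hence \eqref{eq:lip} holds with $\kappa=\max(1,2s/\tau)$. The Gaussian pivot is therefore asymptotically valid given any set of winners, however improbable, as long as $s^3\log p=o(\sqrt n)$.
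\end{example}

\subsection{Optimality in the classical setting}

Now fix $F$ and $p$. Let $\psi_0\ne0$ and the coordinates of $\xi$ be centered and square integrable, and let $\xi$ have nonsingular covariance. We think of $\psi_0$ as the influence function of the target. Put $T_n=n^{-1/2}\psi_0[D]$ and $Z_n=n^{-1/2}\xi[D]$, and define $G$ with $\psi_0$ in place of $\phi$. We assume that under $F$ the selection weights satisfy
\begin{equation}\label{eq:regular}
W_n(D)-w(Z_n)\to0\quad\text{in probability},
\end{equation}
where $w:\R^p\to[0,1]$ is almost everywhere continuous and not almost everywhere zero. This covers affine selection events in asymptotically linear statistics under local alternatives, with or without randomization.

Let $P_n=P(u_n)$ be built from a function $\psi_n$ with bound $B_n=o(n^{1/4})$ and log ratio $\lambda_n$. Both $\psi_n$ and $u_n$ may depend on a separate part of the holdout. We assume that the whole holdout has size $o(n)$ and that, in probability under $F$,
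\begin{equation}\label{eq:tuning}
\|\psi_n-\psi_0\|_{L^2(F)}\to0,\qquad L/\sqrt n\to\infty,\qquad L|u_n-\lambda_n|\to0 .
\end{equation}
The exact test of Section~\ref{sec:path} satisfies \eqref{eq:tuning} with $\psi_n=\psi_0$ bounded, $u_n=0$, $\bar L=\infty$ and $\sqrt n\ll m\ll n$. Appendix~\ref{app:regression} verifies it for the regression procedure, with $u_n=(\theta(F)-\hat\theta)/\hat a$.

As usual, $F_n$ is a \emph{local sequence with score $g$} if
\[
\int\big\{\sqrt n(dF_n^{1/2}-dF^{1/2})-\tfrac12g\,dF^{1/2}\big\}^2\to0 .
\]
It is a null sequence if $\E[g\psi_0]=0$, and an alternative if $\E[g\psi_0]>0$. A sequence of tests is \emph{asymptotically similar} if its selective rejection probability tends to $\alpha$ along every null sequence.

\begin{theorem}\label{thm:efficient}
Assume \eqref{eq:regular} and \eqref{eq:tuning}.
\begin{enumerate}
\item[(a)] Along every local sequence, $P_n-G(T_n,Z_n)\to0$ in selective probability.
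\item[(b)] The test $\one\{P_n\le\alpha\}$ is asymptotically similar. Along every alternative, its limiting selective power is at least the upper limit of the power of any asymptotically similar test based on the data and the holdout.
\end{enumerate}
Both statements also hold for the black-box version in Remark~\ref{rem:blackbox}.
\end{theorem}

The competing tests in (b) may use $w$, $\xi$ and all the covariances. Thus finite-sample validity, and treating the algorithm as a black box, cost nothing to first order.

\section{The size of the holdout}\label{sec:lower}

One might hope that an analyst who knows the algorithm completely could manage with a smaller holdout. The next theorem shows that this is false in general, even when power is measured only at distributions under which selection is certain.

\begin{theorem}\label{thm:lower}
For every $n\ge m\ge1$ there are a finite space $\cX$, a function $\psi:\cX\to\{-1,1\}$ and a deterministic selection algorithm with the following property. Let $\varphi$ be any randomized test, based on the data and the holdout, with $\E_F^*\varphi\le\alpha$ for all $F$ such that $\E_F\psi=0$ and $\pi>0$. Define
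\[
\operatorname{pow}(\mu)=\inf\{\E_F^*\varphi:\ \E_F\psi=\mu,\ \pi=1\}.
\]
\begin{enumerate}
\item[(a)] For $0<\mu\le1/2$, we have $\operatorname{pow}(\mu)\le\alpha+C(\sqrt{m\mu}+1/n)$.
\item[(b)] If $m=O(\sqrt n)$, then for any sequence of such tests and every $h>0$,
\[
\limsup_n\operatorname{pow}(h/\sqrt n)<1-\Phi(z_{1-\alpha}-h).
\]
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:lower}. The test $\one\{P(0)\le\alpha\}$, with $\bar L=\infty$, matches both parts. By Theorem~\ref{thm:power}, it has $\operatorname{pow}(\mu)\to1$ when $\mu\le1/2$ and $\mu\min(m,\sqrt n)\to\infty$. By Theorem~\ref{thm:gauss} with $w\equiv1$, it attains the classical power $1-\Phi(z_{1-\alpha}-h)$ when $m/\sqrt n\to\infty$. So full efficiency is compatible with distribution-free validity after every algorithm if and only if $m/\sqrt n\to\infty$.

The algorithm in Theorem~\ref{thm:lower} is artificial, and for regular algorithms Corollary~\ref{cor:clt} gives asymptotic validity with no holdout. Our positive results have limits too. They concern scalar targets and identically distributed observations, so fixed designs are not covered. The $p$-value is randomized. For a very rare outcome of an unstable algorithm it remains valid but may have little power. We do not know whether it is optimal outside the setting of Theorem~\ref{thm:efficient}.

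\section{Proofs}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:gauss} and Corollary \ref{cor:clt}}

Since $\E|\phi|=2$, we have $4\le\sigma^2\le2b$ and $\|\gamma\|_\infty\le2$. Write $\ell=\log(ep)$. Choose $A=A_n$ such that $K=A\sqrt n$ is an even integer, and such that $A/\kappa\to\infty$ slowly enough for
\[
\varepsilon_n:=\big(b^2A^3\ell/\sqrt n\big)^{1/2}\to0,\qquad L/K\to\infty\ \text{in probability}.
\]
With probability tending to one, $K\le J\le L-K$. We condition on values of $(N_+,N_-,J)$ for which this holds, which does not affect the law of $D$. We relabel the path so that $D_0=D$, and normalize $r_0=1$. All stochastic orders refer to $\Pp^*$.

\emph{Step 1: the data after selection.} Changing one entry of $D$ changes $\log W$ by at most $2\kappa/\sqrt n$. The bounded differences inequality gives $\E W^2\le\exp(2\E\log W+2\kappa^2)$, and Jensen's inequality gives $\pi\ge\exp(\E\log W)$. By \eqref{eq:lr} and Cauchy--Schwarz, every event $\mathcal A$ determined by $D$ satisfies
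\begin{equation}\label{eq:transfer}
\Pp^*(\mathcal A)\le e^{\kappa^2}\,\Pp(\mathcal A)^{1/2}.
\end{equation}
Let $\mathcal F=\{1,\phi/b,\xi_1,\dots,\xi_p\}$, a class of functions bounded by one. Combining \eqref{eq:transfer} with the inequalities of Bernstein and Hoeffding gives
\[
T=O_{\Pp^*}(\sigma\kappa+b\kappa^2/\sqrt n)=O_{\Pp^*}(\sigma\kappa),\qquad
\max_{f\in\mathcal F,\,\pm}\big|n^{-1}(f\phi_\pm)[D]-\E f\phi_\pm\big|=O_{\Pp^*}\big(b\kappa\sqrt{\ell/n}\big).
\]
Changing $K$ entries moves each of these averages by at most $2bA/\sqrt n$. So there is an event, determined by $D$ and of probability tending to one, on which all positions $|k|\le K$ are occupied and
\begin{equation}\label{eq:averages}
\max_{|k|\le K}\max_{f\in\mathcal F,\,\pm}\big|n^{-1}(f\phi_\pm)[D_k]-\E f\phi_\pm\big|\le\delta:=3bA\sqrt{\ell/n}.
\end{equation}
We work on this event. Note that $K\delta^2=9\varepsilon_n^2$.

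\emph{Step 2: the path follows the line.} For $f\in\mathcal F$, an up move from $D_k$ changes the sum of $f$ by at most $2$. By \eqref{eq:averages}, the conditional mean of the change is
\[
\E f\phi_+-\frac{(f\phi_-)[D_k]}{\phi_-[D_k]}=\E f\phi+O(\delta).
\]
For a down move it is $-\E f\phi+O(\delta)$. The maximal form of Azuma's inequality and a union bound give
\[
\max_{|k|\le K}\max_{f\in\mathcal F}\big|f[D_k]-f[D]-k\,\E f\phi\big|=O_{\Pp^*}\big(\sqrt{K\ell}+K\delta\big)=O_{\Pp^*}\Big(\frac{\varepsilon_n\sqrt n}{bA}\Big).
\]
Apply this to the coordinates of $\xi$. By \eqref{eq:lip}, uniformly in $|k|\le K$,
\begin{equation}\label{eq:Wline}
\log W(D_k)=\log w(Z+k\gamma/\sqrt n)+O_{\Pp^*}(\varepsilon_n).
\end{equation}
Next apply it to $\phi/b$, and use \eqref{eq:averages} with $f=1$. Uniformly in $-K\le k<K$,
\begin{align}
\log\frac{e^\lambda r_{k+1}}{r_k}&=\log\frac{\phi_-[D_k]}n-\log\frac{\phi_+[D_{k+1}]}n=-\frac{\phi[D_k]}n+O\Big(\frac bn+\delta^2\Big)\notag\\
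&=-\frac T{\sqrt n}-\frac{k\sigma^2}n+o_{\Pp^*}(1/K).\label{eq:slope}
\end{align}
Write $q_k=q_k(\lambda+h/\sqrt n)$ and $g(t)=e^{(h-T)t-\sigma^2t^2/2}w(Z+t\gamma)$. Summing \eqref{eq:slope}, and using \eqref{eq:Wline} and $K\sigma^2/n\to0$, we obtain
\[
\max_{|k|\le K}\big|\log q_k-\log g(k/\sqrt n)\big|=o_{\Pp^*}(1).
\]
On $[-A,A]$ the function $\log g$ has Lipschitz constant at most $3\kappa+|T|+\sigma^2A=o_{\Pp^*}(\sqrt n)$. Therefore
\[
\frac1{\sqrt n}\sum_{k=1}^Kq_k=(1+o_{\Pp^*}(1))\int_0^Ag,\qquad\frac1{\sqrt n}\sum_{k=-K}^{-1}q_k=(1+o_{\Pp^*}(1))\int_{-A}^0g,
\]
and $q_0/\sum_kq_k=o_{\Pp^*}(1)$.

\emph{Step 3: the tails.} Along the path, $\psi_-[D_k]$ decreases and $\psi_+[D_k]$ increases. So $r_{k+1}/r_k$ is decreasing in $k$. By \eqref{eq:slope} at $k=K/2$, for all occupied $k\ge K/2$,
\[
\sqrt n\log(q_{k+1}/q_k)\le3\kappa+|T|-\sigma^2A/2+o_{\Pp^*}(1).
\]
The right side is at most $-1$ with probability tending to one. In that case $q_{k+K/2}\le e^{-A/2}q_k$ for $k\ge K/2$, and hence $\sum_{k>K}q_k\le e^{-A/2}\sum_kq_k$. Likewise $(\log g)'\le-1$ almost everywhere on $[A/2,\infty)$, so $\int_A^\infty g\le e^{-A/2}\int_\R g$. The left tails are treated symmetrically. Since $A\to\infty$, the theorem follows from Step~2. \qed

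\medskip
For the corollary, take $\psi=\xi_j-\E\xi_j$. Then $\lambda=0$ and $|\psi|\le2$, and $a_\pm=\E|\psi|/2\ge v_0/4$. So we may take $b=8/v_0$. Enlarge the probability space by a holdout large enough for Theorem~\ref{thm:gauss} to apply. Along any admissible sequence of $(F,\xi,w,j)$, the pivot $G(T,Z)$ is then within $o_{\Pp^*}(1)$ of the uniform variable $P(0)$. This gives the uniform statement.

By \eqref{eq:transfer} and Hoeffding's inequality, the sample versions of $\gamma$ and $\sigma^2$ have error $O_{\Pp^*}(\kappa\sqrt{\ell/n})$ in the maximum norm. Substituting them changes $\log g$ on $[-A,A]$ by $O_{\Pp^*}(A^3\sqrt{\ell/n})=o_{\Pp^*}(1)$. The tail bound of Step~3 is unaffected. \qed

\subsection{Proof of Theorem \ref{thm:efficient}}

We first show that conditional pivots depend continuously on the selection weight in $L^1$.

\begin{lemma}\label{lem:L1}
Let $\nu$ be a probability measure, let $0\le v\le1$, and let $W,W'\ge0$ have positive finite integrals. Then
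\[
\nu(W)\left|\frac{\nu(vW)}{\nu(W)}-\frac{\nu(vW')}{\nu(W')}\right|\le\nu(|W-W'|).
\]
\end{lemma}

\begin{proof}
With $c=\nu(vW')/\nu(W')\in[0,1]$, the left side equals $|\nu((v-c)(W-W'))|$.
\end{proof}

\emph{Part (a).} We first work under $F$, conditionally on the part of the holdout that determines $\psi_n$. Fix $\varepsilon>0$. For a centered square integrable $\xi'$, put $Z_n'=n^{-1/2}\xi'[D]$, and let $(T_\infty,Z_\infty,Z'_\infty)$ be the Gaussian limit of $(T_n,Z_n,Z_n')$. Choose a Lipschitz function $w'\le1$ that is bounded away from zero, and then a bounded centered $\xi'$ close to $\xi$ in $L^2$, so that
\[
\E|w(Z_\infty)-w'(Z'_\infty)|<\varepsilon .
\]
Let $P'$ be the pivot computed from the same path with the weight $W'(D)=w'(Z_n')$, and let $G'$ be the corresponding Gaussian pivot. We make three comparisons.

First, apply Lemma~\ref{lem:L1} with $\nu$ from \eqref{eq:nu}. Since $\nu(W_n)$ is the conditional mean of $W_n(D)$ given the path,
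\[
\limsup_n\E\big[W_n(D)\,|P(\lambda_n)-P'(\lambda_n)|\big]\le\limsup_n\E|W_n(D)-W'(D)|\le\varepsilon .
\]

Second, after rescaling $\xi'$, Theorem~\ref{thm:gauss} applies to $W'$ with $\kappa$ and $p$ fixed and $b=O(B_n)$. Its conclusion also holds before selection, because $w'$ is bounded below. The centered functions $\phi$ built from $\psi_n$ converge in $L^2$ to a positive multiple of $\psi_0$. Moreover, for $w'$ the expression \eqref{eq:G} is continuous in $(\tau,z,\gamma,\sigma)$. Hence $P'(\lambda_n)-G'(T_n,Z_n')\to0$ in probability.

Third, for almost every $z$, Fubini's theorem shows that $w$ is continuous at $z$ and at $z+t\gamma$ for almost every $t$. At such $z$ the bounded function $w(z)|G(\tau,z)-G'(\tau,z')|$ is jointly continuous. This is clear if $w(z)=0$. Otherwise the denominator of $G$ is positive, and dominated convergence applies. Thus
\[
\E\big[w(Z_n)|G(T_n,Z_n)-G'(T_n,Z_n')|\big]\to\E\big[w(Z_\infty)|G(T_\infty,Z_\infty)-G'(T_\infty,Z_\infty')|\big].
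\]
The limit is at most $\varepsilon$, by Lemma~\ref{lem:L1} applied to the law of $T_\infty$ given the residuals of $(Z_\infty,Z'_\infty)$ on $T_\infty$.

Since $\varepsilon$ is arbitrary, $W_n(D)|P(\lambda_n)-G(T_n,Z_n)|\to0$ in probability. By Theorem~\ref{thm:exact}(b) and \eqref{eq:tuning}, we may replace $\lambda_n$ by $u_n$. By contiguity, the convergence holds along every local sequence, and $\pi$ stays bounded away from zero. This proves (a).

For the black-box version, condition on the path, $J$ and $U$, before selection. Replacing the $W_n(D_k)$ by independent indicators with these means perturbs $\nu(vW_n)$ and $\nu(W_n)$ by centered variables of variance at most $\max_k\nu_k$. This tends to zero by \eqref{eq:maxnu}. Also $\Pp^*(\nu(W_n)\le t)\le t/\pi$ for every $t>0$. So the pivot changes by $o_{\Pp^*}(1)$.

\emph{Part (b).} This is an asymptotic form of the argument of \citet{fst}. We use two standard facts \citep[Chapters 6 and 25]{vdv}. Every centered $g\in L^2(F)$ is the score of a local sequence. Along such a sequence, the log likelihood ratio of $D$ is $n^{-1/2}g[D]-\E g^2/2+o_{\Pp}(1)$, and a holdout of size $o(n)$ adds only $o_\Pp(1)$.

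Fix an alternative with score $g$, and let $\varphi_n$ be asymptotically similar. Let $e_1=\psi_0/\|\psi_0\|_{L^2},e_2,\dots,e_d$ be an orthonormal basis for the span of $\psi_0$, $g$ and the coordinates of $\xi$. Put $V_n=n^{-1/2}e[D]$. Pass to a subsequence along which the power of $\varphi_n$ tends to its upper limit and $(\varphi_n,V_n)$ converges in law under $F$ to some $(\varphi,V)$. Here $V\sim N(0,I_d)$, and $w=w(Z_\infty)$ and $G=G(T_\infty,Z_\infty)$ are functions of $V$. By Le Cam's third lemma, the selective rejection probability at the score $c^Te$ tends to
\[
\E\big[\varphi\,w\,e^{c^TV}\big]\big/\E\big[w\,e^{c^TV}\big].
\]
This equals $\alpha$ whenever $c_1=0$. By uniqueness of Laplace transforms,
\[
\E[(\varphi-\alpha)w\mid V_2,\dots,V_d]=0 .
\]
Now apply the Neyman--Pearson lemma conditionally on $V_2,\dots,V_d$. Under this constraint, the power at any $c$ with $c_1>0$ is maximized by rejecting in the upper $\alpha$-tail of the $w$-weighted conditional law of $V_1$. That test is $\one\{G\le\alpha\}$. It satisfies the constraint, and by (a) it is the limit of $\one\{P_n\le\alpha\}$. \qed

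\begin{thebibliography}{99}\small

\bibitem[Bahadur and Savage(1956)]{bs} Bahadur, R. R. and Savage, L. J. (1956). The nonexistence of certain statistical procedures in nonparametric problems. \emph{Ann. Math. Statist.} 27.

\bibitem[Bakshi et al.(2026)]{bakshi} Bakshi, S., Gao, L., Gao, Z. and Panigrahi, S. (2026). Flexible inference for winners with conditional validity. arXiv:2607.18545.

\bibitem[Besag and Clifford(1989)]{bc} Besag, J. and Clifford, P. (1989). Generalized Monte Carlo significance tests. \emph{Biometrika} 76.

\bibitem[Chen and Gao(2026)]{chengao} Chen, Y. T. and Gao, L. L. (2026). Selective inference for clustering under unknown covariance. arXiv:2610.17458.

\bibitem[Chernozhukov et al.(2018)]{dml} Chernozhukov, V., Chetverikov, D., Demirer, M., Duflo, E., Hansen, C., Newey, W. and Robins, J. (2018). Double/debiased machine learning for treatment and structural parameters. \emph{Econom. J.} 21.

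\bibitem[Cox(1975)]{cox} Cox, D. R. (1975). A note on data-splitting for the evaluation of significance levels. \emph{Biometrika} 62.

\bibitem[Dwork et al.(2015)]{dwork} Dwork, C., Feldman, V., Hardt, M., Pitassi, T., Reingold, O. and Roth, A. (2015). The reusable holdout: preserving validity in adaptive data analysis. \emph{Science} 349.

\bibitem[Fithian et al.(2014)]{fst} Fithian, W., Sun, D. and Taylor, J. (2014). Optimal inference after model selection. arXiv:1410.2597.

\bibitem[Freidling et al.(2024)]{freidling} Freidling, T., Zhao, Q. and Gao, Z. (2024). Selective randomization inference for adaptive experiments. Preprint.

\bibitem[Gunsilius et al.(2026)]{agents} Gunsilius, F., Van Dijcke, D. and W\"uthrich, K. (2026). Inference after coding agents. arXiv:2611.23174.

\bibitem[Hardt and Ullman(2014)]{hu} Hardt, M. and Ullman, J. (2014). Preventing false discovery in interactive data analysis is hard. \emph{Proc. 55th FOCS}.

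\bibitem[He and Liu(2026)]{he26} He, J. and Liu, S. (2026). Pseudo-marginal sampling for selective inference. arXiv:2611.13492.

\bibitem[Lee et al.(2016)]{lee} Lee, J. D., Sun, D. L., Sun, Y. and Taylor, J. E. (2016). Exact post-selection inference, with application to the lasso. \emph{Ann. Statist.} 44.

\bibitem[Liu et al.(2022)]{liu22} Liu, S., Markovic-Voronov, J. and Taylor, J. (2022). Black-box selective inference via bootstrapping. arXiv:2203.14504.

\bibitem[Liu and Panigrahi(2025)]{liu25} Liu, S. and Panigrahi, S. (2025). Flexible selective inference with flow-based transport maps. arXiv:2506.01150.

\bibitem[Markovic and Taylor(2016)]{mt16} Markovic, J. and Taylor, J. (2016). Bootstrap inference after using multiple queries for model selection. arXiv:1612.07811.

\bibitem[Markovic et al.(2019)]{mtt19} Markovic, J., Taylor, J. and Taylor, J. (2019). Inference after black box selection. Preprint.

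\bibitem[Neal(1994)]{neal} Neal, R. M. (1994). An improved acceptance procedure for the hybrid Monte Carlo algorithm. \emph{J. Comput. Phys.} 111.

\bibitem[Neufeld et al.(2026)]{review} Neufeld, A., Perry, R. and Witten, D. (2026). Inference conditional on selection: a review. arXiv:2604.09779.

\bibitem[Panigrahi(2023)]{panigrahi} Panigrahi, S. (2023). Carving model-free inference. \emph{Ann. Statist.} 51.

\bibitem[Perry et al.(2026)]{perry} Perry, R., Panigrahi, S. and Witten, D. (2026). Post-selection inference for penalized M-estimators via score thinning. arXiv:2601.13514.

\bibitem[Pinelis(2009)]{pinelis} Pinelis, I. (2009). Optimal two-value zero-mean disintegration of zero-mean random variables. \emph{Electron. J. Probab.} 14.

\bibitem[Rasines and Young(2023)]{ry} Rasines, D. G. and Young, G. A. (2023). Splitting strategies for post-selection inference. \emph{Biometrika} 110.

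\bibitem[Rinaldo et al.(2019)]{rwg} Rinaldo, A., Wasserman, L. and G'Sell, M. (2019). Bootstrapping and sample splitting for high-dimensional, assumption-lean inference. \emph{Ann. Statist.} 47.

\bibitem[Romano and Wolf(2000)]{rw} Romano, J. P. and Wolf, M. (2000). Finite sample nonparametric inference and large sample efficiency. \emph{Ann. Statist.} 28.

\bibitem[Tian and Taylor(2017)]{tt17} Tian, X. and Taylor, J. (2017). Asymptotics of selective inference. \emph{Scand. J. Stat.} 44.

\bibitem[Tian and Taylor(2018)]{tt18} Tian, X. and Taylor, J. (2018). Selective inference with a randomized response. \emph{Ann. Statist.} 46. arXiv:1507.06739.

\bibitem[Tibshirani et al.(2018)]{trtw} Tibshirani, R. J., Rinaldo, A., Tibshirani, R. and Wasserman, L. (2018). Uniform asymptotic inference and the bootstrap after model selection. \emph{Ann. Statist.} 46.

\bibitem[van der Vaart(1998)]{vdv} van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.

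\bibitem[Vershynin(2012)]{vershynin} Vershynin, R. (2012). Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing}. Cambridge University Press.

\bibitem[Zrnic and Jordan(2023)]{zj} Zrnic, T. and Jordan, M. I. (2023). Post-selection inference via algorithmic stability. \emph{Ann. Statist.} 51.

\end{thebibliography}

\appendix

\section{Proof of Theorem \ref{thm:regression}}\label{app:regression}

The first two blocks are independent of the selection event, so they have the same law under $\Pp^*$ as under $\Pp$. The orders $O_\Pp$ below concern these blocks only, and their constants depend only on $C_0$. Expectations of $\psi$ and $\tilde\psi$ are taken with the first block fixed.

The procedure is invariant under linear reparametrization of $x_E$. So we may assume $\Sigma=I$ and $\|\eta\|^2\le C_0$. For $m\ge s$ independent isotropic vectors of dimension at most $s$ and bounded sub-Gaussian norm, $\|\hat\Sigma-I\|_{\rm op}=O_\Pp(\sqrt{s/m})$ \citep[Theorem 5.39]{vershynin}. Since $\E[x_Ee]=0$ and $\E\|x_Ee\|^2=O(s)$, we also have $\|\hat\beta-\beta\|=O_\Pp(\sqrt{s/m})$. Consequently
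\[
\E\tilde\psi=\eta^T\hat\Sigma^{-1}(\beta-\hat\beta)=\theta-\hat\theta+O_\Pp(s/m),\qquad\|\tilde\psi-\psi_0\|_{L^2}=O_\Pp(\sqrt{s/m}).
\]
With probability tending to one, $\tilde\psi$ is a product of two variables of bounded sub-Gaussian norm. It then has exponential tails, and $\|\psi-\tilde\psi\|_{L^2}=o(1/n)$. So the last display also holds for $\psi$.

By H\"older's inequality, $\E\psi_0^2\le(\E|\psi_0|)^{2/3}(\E\psi_0^4)^{1/3}$. Hence $a_0=\E|\psi_0|/2$ is bounded away from zero and infinity, and $a_\pm=a_0+o_\Pp(1)$. With $\bar a=(a_++a_-)/2$, we have $\hat a=\bar a+O_\Pp(m^{-1/2})$ and
\[
\lambda=2\operatorname{artanh}\frac{\E\psi}{2\bar a}=\frac{\E\psi}{\bar a}+O_\Pp\big((s/m)^{3/2}\big).
\]
Therefore $u_n=(\theta-\hat\theta)/\hat a$ satisfies $u_n-\lambda=O_\Pp(s/m)$, and
\[
\bar L\,|u_n-\lambda|=O_\Pp\big((s\sqrt n/m)^{1/2}\big)=o_\Pp(1).
\]
The interval covers $\theta$ exactly when $\alpha/2\le P(u_n)\le1-\alpha/2$. Given the first two blocks, Theorem~\ref{thm:exact} shows that $P(\lambda)$ is uniform under $\Pp^*$, and that $|P(u_n)-P(\lambda)|\le\bar L|u_n-\lambda|/4$. This bound does not involve the selection algorithm, which proves the coverage statement.

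Finally, $\bar L/\sqrt n\to\infty$ and $m/(B\sqrt n)\to\infty$. So $L/\sqrt n\to\infty$ in probability, which completes the verification of \eqref{eq:tuning}. Also $\sigma=O_\Pp(1)$, so \eqref{eq:Delta} gives $\Delta=O_\Pp(n^{-1/2})$. The statement on length follows from Theorem~\ref{thm:power}. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

We use the standard parity scheme for sharing a secret. Whether a data set is selected can be read from its $n$ members together, but not from fewer. Encryption was used to hide information from the analyst in the lower bounds of \citet{hu}.

\emph{The algorithm.} Choose $R$ so large that $\zeta=(n+m)^2/R\le2^{-n-1}/n$. A \emph{type} is a pair $v=(i,y)$ in $\mathcal V=\{1,\dots,R\}\times\{-1,1\}$. Let $\mathcal S$ be the collection of $n$-element subsets of $\mathcal V$. An observation is a pair $(v,c)\in\mathcal V\times\{0,1\}^{\mathcal S}$, and $\psi(v,c)=y$. The algorithm selects $D=((v_j,c_j))_{j\le n}$ unless the $v_j$ are distinct and $\sum_jc_j(\{v_1,\dots,v_n\})$ is odd.

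\emph{The distributions.} For $S\in\mathcal S$, let $H(S)$ be the number of types in $S$ with $y=1$. Given $A\subseteq\Z$, draw a table $c=(c_v(S))_{v\in\mathcal V,S\in\mathcal S}$ of bits with independent columns. Column $S$ is uniform subject to one constraint: $\sum_{v\in S}c_v(S)$ is even if $H(S)\in A$, and odd otherwise. Let $F_{\mu,c}$ be the law of $(v,c_v)$, where $i$ is uniform and $y$ is independent with mean $\mu$. When $A=\Z$, every such law has $\pi=1$.

\emph{What the test sees.} Let $\mathcal E$ be the event that the $n+m$ observed labels $i$ are distinct. It is independent of the signs and has probability at least $1-\zeta$. Let $H$ be the number of positive signs in $D$. On $\mathcal E$, selection occurs if and only if $H\in A$.

Condition on the observed types, and let $O$ be the set they form. If $S\not\subseteq O$, the observed entries of column $S$ are independent fair bits, whatever $A$ is. If $S\subseteq O$, then $|H(S)-H|\le m$. Put
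\[
A^\circ=\{k\in\Z:\{k-m,\dots,k+m\}\subseteq A\}.
\]
It follows that on $\mathcal E\cap\{H\in A^\circ\}$, the conditional law of the observations is the same as for $A=\Z$.

Let $\tilde\varphi$ be the conditional mean of the test given $\mathcal E$ and the $n+m$ signs, when $A=\Z$. Write $\E_\mu$ and $\Pp_\mu$ for the law of independent signs with mean $\mu$, and put $\bar\varphi(k)=\E_0[\tilde\varphi\mid H=k]$. The level condition says that $\E[\varphi W]\le\alpha\E W$ under each $F_{0,c}$. Averaging over the table gives
\[
(1-\zeta)\,\E_0\big[\bar\varphi(H)\one\{H\in A^\circ\}\big]\le\alpha\{\Pp_0(H\in A)+\zeta\}.
\]
Since $\Pp_0(H\in A)$ is either zero or at least $2^{-n}$, we obtain
\begin{equation}\label{eq:constraint}
\E_0\big[\bar\varphi(H)\one\{H\in A^\circ\}\big]\le(\alpha+1/n)\,\Pp_0(H\in A)\qquad\text{for every }A\subseteq\Z .
\end{equation}
Next, average the power over the table with $A=\Z$. By Pinsker's inequality, replacing the holdout signs by fair signs costs at most $\mu\sqrt m$. Given $H$, the arrangement of the signs in $D$ does not depend on $\mu$. Therefore
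\begin{equation}\label{eq:powbound}
\operatorname{pow}(\mu)\le\E_\mu\bar\varphi(H)+\mu\sqrt m+\zeta .
\end{equation}

\emph{Part (a).} We may assume $m\mu\le1$. Partition $\Z$ into blocks $A$ of $l=\lceil\sqrt{m/\mu}\rceil$ consecutive integers. By averaging over the offset, we can arrange that $H$ falls outside all the sets $A^\circ$ with $\Pp_\mu$-probability at most $2m/l$. Within a block, the likelihood ratio $(1+\mu)^H(1-\mu)^{n-H}$ varies by a factor of at most $e^{3\mu l}$. Applying \eqref{eq:constraint} to each block and summing gives
\[
\E_\mu\bar\varphi(H)\le2m/l+e^{3\mu l}(\alpha+1/n).
\]
Since $m/l\le\sqrt{m\mu}$ and $\mu l\le2\sqrt{m\mu}$, part (a) follows from \eqref{eq:powbound}.

\emph{Part (b).} Suppose $m\le c_0\sqrt n$, and write $z=z_{1-\alpha}$. Pass to a subsequence along which $\operatorname{pow}(h/\sqrt n)$ tends to its upper limit and $(\bar\varphi(H),(2H-n)/\sqrt n)$ converges in law under $\Pp_0$ to some $(\varphi_\infty,V)$. Here $V\sim N(0,1)$. Apply \eqref{eq:constraint} with $A=\Z$, and then with $A=\{k:(2k-n)/\sqrt n\ge z-2c_0\}$. This gives
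\[
\E\varphi_\infty\le\alpha,\qquad\E\big[\varphi_\infty\one\{V\ge z\}\big]\le\alpha\{1-\Phi(z-2c_0)\}<\alpha .
\]
By \eqref{eq:powbound} and Le Cam's third lemma, the upper limit of the power is at most $\E[\varphi_\infty e^{hV-h^2/2}]$. By the Neyman--Pearson lemma, this is at most $1-\Phi(z-h)$, with equality only if $\varphi_\infty=\one\{V\ge z\}$ almost surely. The second inequality in the display excludes that case. \qed

\end{document}
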